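\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[top=3.5cm,bottom=3.5cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{{\sf d}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\LSI}{\mathrm{LSI}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{\bf A conditioning principle for logarithmic Sobolev inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that logarithmic Sobolev inequalities survive conditioning on finitely many constraints, with constants independent of the dimension. For linear constraints we assume only a lower bound, of any size, on the Hessian of the potential, and a uniform inequality for the exponential tilts of the measure in the constrained directions. No product structure or spatial mixing is needed. Thus, for continuous spin systems, a log-Sobolev inequality for the Glauber dynamics which is uniform in the external field implies the diffusive inequality for the Kawasaki dynamics. In particular, the canonical ensembles of the lattice $\varphi^4$ model, in any dimension, satisfy a uniform log-Sobolev inequality if and only if the susceptibility is finite. For nonlinear constraints we start from a log-Sobolev inequality on the associated submanifold of Wasserstein space. For finitely many eigenfunction constraints on a compact manifold, this establishes the link suggested by Chaintron and Lacker between functional inequalities on such submanifolds and concentration of conditioned empirical measures.
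\end{abstract}

\tableofcontents

\section{Introduction}

A probability measure $\mu$ on $\R^n$, or on a Riemannian manifold, satisfies the logarithmic Sobolev inequality $\LSI(\lambda)$ if
\begin{equation}\label{eq:LSI}
H(\nu\,|\,\mu)\le \frac{1}{2\lambda}I(\nu\,|\,\mu)\quad\text{for all }\nu,\qquad I(\nu\,|\,\mu):=\int\Big|\nabla\log\frac{\d\nu}{\d\mu}\Big|^2\d\nu,
\end{equation}
where $H$ is relative entropy. This inequality implies Gaussian concentration, Talagrand's transport inequality \cite{OV00}, and exponential convergence of the Langevin dynamics. It is stable under products, Lipschitz images and bounded perturbations, with no dependence on the dimension. This paper concerns an operation missing from that list, namely \emph{conditioning}.

Given a function $F$ with values in $\R^k$, there are two ways to impose the constraint $F=0$. Imposing it on average gives a submanifold of Wasserstein space,
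\begin{equation}\label{eq:Fperp}
F^\perp:=\Big\{\nu:\int F\,\d\nu=0\Big\}.
\end{equation}
Imposing it pointwise gives the conditioned measure $\mu_\Sigma=\mu(\cdot\,|\,F=0)$ on the level set $\Sigma=\{F=0\}$. Building on work of Carlen and Gangbo \cite{CG03}, Chaintron and Lacker \cite{CL25} proved Talagrand and HWI inequalities in the induced geometry of $F^\perp$, when $\mu$ is strongly log-concave and the Fokker--Planck flow preserves $F^\perp$. They suggested that inequalities on $F^\perp$ should reflect concentration properties of conditioned systems. They proved a result of this kind for Gaussians conditioned to a sphere, and left the general case open.

Our goals are the following:
\begin{itemize}
\item To prove a general \emph{conditioning principle}, which passes from average constraints to pointwise constraints at a dimension-free cost (Section \ref{se:principle}).
\item To deduce log-Sobolev inequalities for conservative spin systems, up to the critical point in the case of the $\varphi^4$ model (Section \ref{se:applications}).
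\item To prove concentration and large deviation bounds for exactly conditioned empirical measures, in the induced distance (Section \ref{se:empirical}).
\end{itemize}

The same question has a long history in statistical mechanics. There $F$ is a conserved quantity, the tilts $\mu^\theta\propto e^{\theta\cdot F}\mu$ are the \emph{grand canonical} ensembles, and $\mu_\Sigma$ is the \emph{canonical} ensemble. A log-Sobolev inequality for $\mu_\Sigma$, uniform in the size of the system, is a basic tool for hydrodynamic limits. The results we know of each use a particular structure:
\begin{itemize}
\item Lattice gases with discrete spins were treated under spatial mixing conditions in \cite{LY93,Yau96,CMR02}. Ising models satisfying a spectral condition were treated in \cite{BBD25}.
\item For independent real spins, the problem goes back to a question of Varadhan \cite{Var93} on the spectral gap; see also \cite{Cap03}. The log-Sobolev inequality was proved for perturbations of a quadratic potential in \cite{LPY02,Cha03,GOVW09}, and for perturbations of a strongly convex potential by Menz and Otto \cite{MO13}.
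\item For interacting real spins, it is known for weak interactions \cite{Men11,BM13}, and on the one-dimensional lattice for perturbations of a quadratic Hamiltonian \cite{KM20}.
\end{itemize}
The closest in spirit to our work is that of Barthe and Milman \cite{BM13}. They transfer concentration from $\mu$ to $\mu_\Sigma$ and then recover the log-Sobolev inequality. The second step requires the negative part of the Hessian to be small compared with the log-Sobolev constant. We need no such smallness.

\subsection{A general conditioning principle}

We first give an informal statement. The precise versions are Theorems \ref{th:linear} and \ref{th:nonlinear}.

\begin{quote}
\textbf{Conditioning principle} (informal): Suppose that the tilts $\mu^\theta$, $\theta\in\R^k$, satisfy a common log-Sobolev inequality. Then so does $\mu(\cdot\,|\,F=0)$, in the induced geometry of the level set. The constant depends on the number of constraints, but not on the dimension.
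\end{quote}

For linear constraints the result is explicit. If $\mu=e^{-V}$ with $\nabla^2V\ge-K$, and all the tilts satisfy $\LSI(\lambda)$, then $\mu_\Sigma$ satisfies $\LSI(\lambda')$ with
\begin{equation}\label{eq:constant}
\lambda'=\lambda\exp\big(-Ck(1+K/\lambda)^2\big),
\end{equation}
where $C$ is universal. No upper bound on $\nabla^2V$ is assumed. This matters for superquadratic potentials, and for uniformity in the value of the conserved quantity.

The idea comes from the submanifold $F^\perp$. The Fisher information in its induced geometry is $\inf_\theta I(\nu\,|\,\mu^\theta)$, where $\theta$ plays the role of a Lagrange multiplier. The hypothesis therefore gives at once a log-Sobolev inequality on $F^\perp$ (Lemma \ref{le:submanifold}). For a pointwise constraint the multiplier varies from point to point. We draw a \emph{random} multiplier close to its local value, and decompose the test measure according to the outcome. Each piece is then compared with its own tilt. The decomposition costs an amount of Fisher information of order $k$, whatever the dimension, and it can only increase the average entropy. This gives a log-Sobolev inequality with a bounded defect, which we then remove.

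The other ingredients are known. Smoothing by a Gaussian convolution, in order to split a measure into log-concave pieces, follows Bauerschmidt and Bodineau \cite{BB19}; see also \cite{CE22,BBD24}. Removing a defect by a weak Poincar\'e inequality is due to Aida \cite{Aid98} and R\"ockner and Wang \cite{RW01}, and our treatment of a Lipschitz perturbation follows \cite{AS94}. S.~Wang \cite{Wan24} also proves a defective inequality and then tightens it, for mean-field systems with convex energy, which may be viewed as softly constrained systems.

\subsection{The conservative $\varphi^4$ model}

Let $\Lambda_L=\{1,\dots,L\}^d$, and fix $a_4>0$, $a_2\in\R$ and $\beta\ge0$. The $\varphi^4$ measure on $\R^{\Lambda_L}$ is proportional to $e^{-V}$, where
\begin{equation}\label{eq:phi4}
V(\varphi)=\sum_{x\in\Lambda_L}\Big(\frac{a_4}{4}\varphi_x^4+\frac{a_2}{2}\varphi_x^2\Big)-\beta\sum_{x\sim y}\varphi_x\varphi_y,
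\end{equation}
and the last sum runs over nearest-neighbor edges. Bauerschmidt and Dagallier \cite{BD24} proved that it satisfies a log-Sobolev inequality uniformly in $L$ whenever the susceptibility is finite, that is, in the whole high-temperature phase. Their proof rests on correlation inequalities for ferromagnets, which are not available once $\sum_x\varphi_x$ is fixed.

The conditioning principle needs these inequalities only before conditioning. Theorem \ref{th:phi4} shows that the canonical ensembles satisfy a log-Sobolev inequality, uniformly in $L$ and in the magnetization, \emph{if and only if} the susceptibility is finite. In that regime the Kawasaki dynamics therefore relaxes in entropy on the diffusive time scale $L^2$. To our knowledge, this was not previously known up to the critical point for any model with continuous spins.

\subsection{Additional examples}

\begin{enumerate}[(A)]
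\item Corollary \ref{co:Kawasaki} passes from the Glauber to the Kawasaki dynamics for an arbitrary semiconvex Hamiltonian. The interaction may be disordered, frustrated or of long range.
\item Theorem \ref{th:product} characterizes the semiconvex single-site potentials, for spins of any dimension, whose canonical ensembles satisfy a uniform log-Sobolev inequality.
\item Theorem \ref{th:nonlinear} treats nonlinear constraints on a manifold, with no curvature assumption. Its hypothesis is the log-Sobolev inequality on $F^\perp$, and its conclusion keeps almost the same constant, up to a dimension-free defect.
\end{enumerate}

\subsection{Conditioned empirical measures}

Let $\pi$ satisfy $\LSI(\lambda)$ on a compact manifold. Let $\M=f^\perp$, where $f$ is a finite family of eigenfunctions of the associated diffusion operator, and let $\D_\M$ be the length distance induced on $\M$ by $\mathcal W_2$. Condition $N$ independent samples of $\pi$ on the event that their empirical measure $L_N$ lies exactly in $\M$. Under a standard density assumption, Theorem \ref{th:concentration} gives Gaussian concentration for this system with constants independent of $N$. Corollary \ref{co:LD} deduces that
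\[
\limsup_{N\to\infty}\frac1N\log\mathbb P\big(\D_\M(L_N,\pi)\ge r\,\big|\,L_N\in\M\big)\le-\frac{\lambda r^2}{2}.
\]
This is the probabilistic counterpart of the strengthened Talagrand inequality $\D_\M^2(\cdot,\pi)\le(2/\lambda)H(\cdot\,|\,\pi)$ of \cite{CL25}.

In this last setting the constraints have critical points, and we obtain concentration but not a full log-Sobolev inequality. We also do not treat infinitely many constraints, as in the spaces of couplings studied in \cite{CLP23,CL25,CP26}.

\subsection{Outline}

Section \ref{se:general} collects general facts. Section \ref{se:principle} proves the conditioning principle, first for linear and then for nonlinear constraints. Section \ref{se:applications} treats spin systems, and Section \ref{se:empirical} treats conditioned empirical measures.

\section{Generalities on log-Sobolev inequalities}\label{se:general}

Write $\Ent_\mu(h)=\int h\log h\,\d\mu-\int h\,\d\mu\,\log\int h\,\d\mu$. Then \eqref{eq:LSI} says that $\Ent_\mu(g^2)\le(2/\lambda)\int|\nabla g|^2\d\mu$ for locally Lipschitz $g$. We use the following standard facts \cite[Chapters 5 and 9]{BGL14}. The inequality $\LSI(\lambda)$ tensorizes, and it passes to $1$-Lipschitz images and weak limits. It holds when $-\log\mu$ is $\lambda$-convex. It implies the Poincar\'e inequality $\Var_\mu(g)\le\lambda^{-1}\int|\nabla g|^2\d\mu$ and Talagrand's inequality $\mathcal W_2^2(\cdot,\mu)\le(2/\lambda)H(\cdot\,|\,\mu)$. It also implies Herbst's bounds
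\begin{equation}\label{eq:Herbst}
\int e^{tu}\,\d\mu\le e^{t^2/2\lambda},\qquad \mu(u\ge r)\le e^{-\lambda r^2/2},\qquad t\in\R,\ r\ge0,
\end{equation}
for centered $1$-Lipschitz $u$. Finally, the convolution of $\mu$ with a standard Gaussian satisfies $\LSI\big((1+1/\lambda)^{-1}\big)$ \cite{Cha04}.

\subsection{The inequality on a submanifold}

Let $\mu=e^{-V}\mathrm{vol}$ be a probability measure on a complete Riemannian manifold $M$, with $V$ smooth, and let $\mathcal L=\Delta-\nabla V\cdot\nabla$. Let $F:M\to\R^k$ be smooth with $\int F\,\d\mu=0$. The normal space to $F^\perp$ in Otto's geometry is spanned by $\nabla F_1,\dots,\nabla F_k$. Accordingly, we say that $\mu$ \emph{satisfies $\LSI(\lambda)$ on $F^\perp$} if
\begin{equation}\label{eq:LSIperp}
H(\nu\,|\,\mu)\le\frac1{2\lambda}\inf_{\theta\in\R^k}\int\Big|\nabla\log\frac{\d\nu}{\d\mu}-\nabla(\theta\cdot F)\Big|^2\d\nu
\end{equation}
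for every $\nu=g^2\mu\in F^\perp$ with $g$ Lipschitz and compactly supported. This is an analogue of the projected inequality of \cite{CLP23}.

\begin{lemma}\label{le:submanifold}
The measure $\mu$ satisfies $\LSI(\lambda)$ on $F^\perp$ in each of the following cases:
\begin{enumerate}[(1)]
\item Every tilt $\mu^\theta\propto e^{\theta\cdot F}\mu$ is well defined and satisfies $\LSI(\lambda)$.
\item $\mu$ satisfies $\LSI(\lambda)$, and $\mathcal L$ preserves the linear span of $F_1,\dots,F_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1), the integral in \eqref{eq:LSIperp} is $I(\nu\,|\,\mu^\theta)$. For $\nu\in F^\perp$, Jensen's inequality gives $H(\nu\,|\,\mu^\theta)=H(\nu\,|\,\mu)+\log\int e^{\theta\cdot F}\d\mu\ge H(\nu\,|\,\mu)$. In case (2), we have $\int\nabla(g^2)\cdot\nabla F_a\,\d\mu=-\int\mathcal LF_a\,\d\nu=0$, so the infimum is attained at $\theta=0$.
\end{proof}

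Case (2) is the invariance hypothesis of \cite{CL25}, where the corresponding equality of slopes was observed.

\subsection{Removing a defect}

The next two lemmas are a quantitative form of the argument in \cite{Aid98,RW01}.

\begin{lemma}\label{le:tighten}
Let $Q$ be a probability measure on a Riemannian manifold, and let $A,B,\epsilon>0$. Suppose that
\begin{equation}\label{eq:defective}
\Ent_Q(g^2)\le A\int|\nabla g|^2\,\d Q+B\int g^2\,\d Q
\end{equation}
for all bounded locally Lipschitz $g$. Suppose also that $\int|\nabla u|^2\d Q\ge\epsilon$ for every locally Lipschitz $u$ with values in $[0,1]$ and $\Var_Q(u)\ge e^{-2B-6}$. Then
\[
\Ent_Q(g^2)\le(B+3)\max(A,1/\epsilon)\int|\nabla g|^2\,\d Q.
\]
\end{lemma}
\begin{proof}
First let $g\ge0$ satisfy $\int g^2\d Q=1$ and $Q(g>0)\le1/2$. Suppose that $\int|\nabla g|^2\d Q\le1/A$. Then \eqref{eq:defective} gives $\int g^2\log_+g^2\,\d Q\le B+2$. With $S=e^{B+2}$, it follows that $\int_{\{g>S\}}g^2\d Q\le1/2$. The function $u=\min(g/S,1)$ vanishes with probability at least $1/2$, so
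\[
\Var_Q(u)\ge\frac12\int u^2\,\d Q\ge\frac1{4S^2}\ge e^{-2B-6}.
\]
Hence $\int|\nabla g|^2\d Q\ge\epsilon$. In all cases, therefore, $\int|\nabla g|^2\d Q\ge\min(1/A,\epsilon)$.

For general $g$, apply this to the positive and negative parts of $g$ minus a median. We get the Poincar\'e inequality with constant $\max(A,1/\epsilon)$. Conclude by \eqref{eq:defective} and Rothaus' inequality $\Ent_Q(g^2)\le\Ent_Q\big((g-\int g\,\d Q)^2\big)+2\Var_Q(g)$ \cite[Lemma 5.1.4]{BGL14}.
\end{proof}

\begin{lemma}\label{le:cutoff}
Let $P$ satisfy $\LSI(1/\kappa)$, let $\xi$ be $A$-Lipschitz, and let $R>0$. If $u$ is measurable with values in $[0,1]$, and locally Lipschitz near $\{\xi\le R+1\}$, then
\[
\Var_P(u)\le4\kappa\int_{\{\xi\le R+1\}}|\nabla u|^2\,\d P+(4\kappa A^2+2)\,P(\xi>R).
\]
\end{lemma}
\begin{proof}
Let $\zeta=\min\big((R+1-\xi)_+,1\big)$. Then $\Var_P(u)\le2\Var_P(\zeta u)+2P(\xi>R)$. Apply the Poincar\'e inequality to $\zeta u$.
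\end{proof}

\section{The conditioning principle}\label{se:principle}

\subsection{Linear constraints}

The following is our main result.

\begin{theorem}\label{th:linear}
Let $\mu(\d x)=e^{-V(x)}\d x$ be a probability measure on $\R^n$, where $V:\R^n\to\R$ and $V+\frac K2|\cdot|^2$ is convex for some $K\ge0$. Let $\Sigma$ be an affine subspace of codimension $k$, with $1\le k<n$. Suppose that, for every vector $\theta$ orthogonal to $\Sigma$, the tilt $\mu^\theta(\d x)\propto e^{\theta\cdot x}\mu(\d x)$ is well defined and satisfies $\LSI(\lambda)$. Then $e^{-V}$ is integrable on $\Sigma$, and the probability measure $\mu_\Sigma\propto e^{-V}|_\Sigma$ satisfies $\LSI(\lambda')$ with
\[
\lambda'=\lambda\exp\big(-Ck(1+K/\lambda)^2\big),
\]
where $C$ is a universal constant.
\end{theorem}

The hypothesis does not change when $\Sigma$ is translated, so the conclusion is uniform over all parallel subspaces. We need two facts about log-concave measures. The first is classical; see \cite{Fra97}. The second takes the place of the local limit theorems used in earlier work.

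\begin{lemma}\label{le:logconcave}
\begin{enumerate}[(1)]
\item Let $\phi:\R^j\to\R$ be convex, and let $q\propto e^{-\phi}$ be a probability measure. Then $\phi\big(\int x\,\d q\big)\le\int\phi\,\d q\le\min\phi+j$.
\item Let $\eta=e^{-W}$ be a probability density on $\R^{n-k}\times\R^k$, with $W$ finite and $\frac12$-convex. Suppose its barycenter has the form $(\bar z,0)$. Then the barycenter $\bar z_0$ of the probability density proportional to $e^{-W(\cdot,0)}$ satisfies $|\bar z_0-\bar z|\le7\sqrt k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first inequality is Jensen's. If $x_*$ minimizes $\phi$, then $\phi(x)-\phi(x_*)\le\nabla\phi(x)\cdot(x-x_*)$ a.e. Integration by parts shows that the right-hand side has mean $j$.

(2) Fix a unit vector $e\in\R^{n-k}$, and let $e^{-\phi}$ be the density on $\R^{1+k}$ of the image of $\eta$ under $(z,s)\mapsto(e\cdot z,s)$. By Pr\'ekopa's theorem, $\phi$ is $\frac12$-convex. The barycenter of $e^{-\phi}$ is $y=(e\cdot\bar z,0)$. The barycenter of its restriction to the line $\{s=0\}$ is $y_0=(e\cdot\bar z_0,0)$. Apply (1) on this line, which contains $y$, and then on $\R^{1+k}$:
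\[
\phi(y_0)\le\phi(y)+1\le\min\phi+k+2.
\]
By $\frac12$-convexity, both $y$ and $y_0$ lie within distance $2\sqrt{k+2}$ of the minimizer of $\phi$. Thus $|e\cdot(\bar z_0-\bar z)|\le4\sqrt{k+2}\le7\sqrt k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:linear}]
Choose coordinates $x=(z,s)\in\R^{n-k}\times\R^k$ in which $\Sigma=\{s=0\}$. A dilation multiplies $K$ and $\lambda$ by the same factor, so we may assume $K+\lambda=1/2$. Then $V+\frac12|\cdot|^2$ is $\frac12$-convex, and
\[
\kappa:=1+1/\lambda\le3(1+K/\lambda).
\]
It suffices to prove that $\mu_\Sigma$ satisfies $\LSI(e^{-C\kappa^2k})$. In this proof $C$ denotes universal constants, and $\gamma$ is the standard Gaussian density on $\R^k$.

\medskip\noindent\emph{Step 1: Gaussian smoothing.} For $y=(w,t)\in\R^{n-k}\times\R^k$, define
\[
\Psi(y)=\log\int_{\R^n}e^{y\cdot x-V(x)-|x|^2/2}\,\d x,\qquad
\Psi_0(w)=\log\int_{\R^{n-k}}e^{w\cdot z-V(z,0)-|z|^2/2}\,\d z.
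\]
Let $\eta_y$ and $\eta^0_w$ be the probability measures proportional to the two integrands. Both satisfy $\LSI(1/2)$, and their barycenters are $\nabla\Psi(y)$ and $\nabla\Psi_0(w)$. Since $\nabla^2\Psi(y)$ is the covariance matrix of $\eta_y$, we have $0<\nabla^2\Psi\le2$.

The function $\Psi(w,\cdot)$ is coercive because $\eta_y$ has full support. It thus has a unique minimizer $t_*(w)$, which is smooth in $w$. Set
\[
\Psi_*(w)=\Psi(w,t_*(w)),\qquad D(w,t)=\Psi(w,t)-\Psi_*(w)\ge0,\qquad \ell=\Psi_0-\Psi_*.
\]
With $y_*=(w,t_*(w))$, we have $\nabla\Psi(y_*)=(\nabla\Psi_*(w),0)$. Therefore
\[
\nabla D(y)=\nabla\Psi(y)-\nabla\Psi(y_*),\qquad D(y)=\Psi(y)-\Psi(y_*)-\nabla\Psi(y_*)\cdot(y-y_*).
\]
We obtain
\begin{equation}\label{eq:gradients}
|\nabla D|^2\le4D,\qquad|\nabla\ell|\le7\sqrt k.
\end{equation}
The first bound is the co-coercivity inequality for a convex function with $2$-Lipschitz gradient, and it shows that $\sqrt D$ is $1$-Lipschitz. The second is Lemma \ref{le:logconcave}(2) applied to $\eta_{y_*}$, whose section at $s=0$ is $\eta^0_w$.

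For $\theta\in\R^k$, consider the probability measures
\[
P_\theta(\d w,\d t)=\frac1{Z_\theta}e^{\Psi(w,t)-|w|^2/2}\gamma(t-\theta)\,\d w\,\d t,\qquad
Q(\d w)=\frac1{Z_*}e^{\Psi_*(w)-|w|^2/2}\,\d w.
\]
Completing the squares shows that $P_\theta$ is the law of $X+G+(0,\theta)$, where $X\sim\mu^\theta$ and $G$ is an independent standard Gaussian vector. Hence $Z_\theta<\infty$, and $P_\theta$ satisfies $\LSI(1/\kappa)$. Moreover, $Z_*\le Z_\theta$ and
\begin{equation}\label{eq:PQ}
P_\theta(\d w,\d t)=\frac{Z_*}{Z_\theta}e^{D(w,t)}\gamma(t-\theta)\,Q(\d w)\,\d t.
\end{equation}

\medskip\noindent\emph{Step 2: A random Lagrange multiplier.} We claim that every probability measure $m=hQ$, with $\sqrt h$ locally Lipschitz, satisfies
\begin{equation}\label{eq:key}
H(m\,|\,Q)+\log\frac{\inf_\theta Z_\theta}{Z_*}\le\kappa I(m\,|\,Q)+C\kappa k.
\end{equation}
By approximation, we may assume that $h$ is smooth and that $h$, $1/h$ and $\nabla h$ are bounded.

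Let $q_w(t)$ be the probability density on $\R^k$ proportional to $e^{-D(w,t)}$. Draw $w$ from $m$, then $t$ from $q_w$, and then $\theta$ from $\gamma(\cdot-t)$. Let $\E$ denote the resulting expectation. By Lemma \ref{le:logconcave}(1) and \eqref{eq:gradients},
\begin{equation}\label{eq:ED}
\E[D\,|\,w]\le k,\qquad\E\big[|\nabla D|^2\,\big|\,w\big]\le4k.
\end{equation}
Let $r$ be the density of $\theta$, and let $\nu_\theta$ be the conditional law of $(w,t)$ given $\theta$. The Gaussian factor in $\nu_\theta$ cancels the one in \eqref{eq:PQ}, so
\begin{equation}\label{eq:density}
\frac{\d\nu_\theta}{\d P_\theta}(w,t)=h(w)\,\frac{q_w(t)}{r(\theta)}\,e^{-D(w,t)}\,\frac{Z_\theta}{Z_*}.
\end{equation}
The gradient in $(w,t)$ of the logarithm of \eqref{eq:density} is
\[
(\nabla\log h,0)-2\nabla D+\big(\E[\nabla_wD\,|\,w],0\big).
\]
Here we may differentiate the normalizing constant of $q_w$ under the integral, because $\sqrt D$ is Lipschitz. By \eqref{eq:ED}, the last two terms together have $L^2$ norm at most $6\sqrt k$. Thus
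\[
\E\,I(\nu_\theta\,|\,P_\theta)\le2I(m\,|\,Q)+72k.
\]
For the entropy, note that $\E[r(\theta)/q_w(t)]=\iint r(\theta)\gamma(\theta-t)\,\d t\,\d\theta=1$. By Jensen's inequality, $\E\log(q_w(t)/r(\theta))\ge0$. Then \eqref{eq:density} and \eqref{eq:ED} give
\[
\E\,H(\nu_\theta\,|\,P_\theta)\ge H(m\,|\,Q)-k+\log\frac{\inf_\theta Z_\theta}{Z_*}.
\]
Since each $P_\theta$ satisfies $\LSI(1/\kappa)$, the last two displays prove \eqref{eq:key}.

\medskip\noindent\emph{Step 3: A defective inequality for the smoothed section.} Taking $m=Q$ in \eqref{eq:key}, we find $\theta_0$ with $Z_{\theta_0}\le e^{C\kappa k}Z_*$. Write $P=P_{\theta_0}$ and $\gamma_0=\gamma(\cdot-\theta_0)$. By \eqref{eq:PQ},
\begin{equation}\label{eq:domination}
Q\otimes\gamma_0\le e^{C\kappa k}P,\qquad\int e^{-D}\,\d P\ge e^{-C\kappa k}.
\end{equation}
Add a constant to $\ell$ so that $\int\ell\,\d P=0$. By \eqref{eq:Herbst}, \eqref{eq:gradients} and \eqref{eq:domination}, we have $\int e^{\pm\ell}\d Q\le e^{C\kappa k}$. The product of these two integrals is at least $1$, so
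\begin{equation}\label{eq:ell}
\Big|\log\int e^{\pm\ell}\,\d Q\Big|\le C\kappa k.
\end{equation}
Let $Q_0$ be the probability measure proportional to $e^\ell Q$, that is, to $e^{\Psi_0(w)-|w|^2/2}\d w$. By Fubini's theorem, $e^{-V}$ is integrable on $\Sigma$, and $Q_0$ is the convolution of $\mu_\Sigma$ with a standard Gaussian.

The entropy inequality $-\int\ell\,\d m\le H(m\,|\,Q)+\log\int e^{-\ell}\d Q$ and \eqref{eq:ell} give $H(m\,|\,Q_0)\le2H(m\,|\,Q)+C\kappa k$. Also, $I(m\,|\,Q)\le2I(m\,|\,Q_0)+Ck$ by \eqref{eq:gradients}. The logarithm in \eqref{eq:key} is nonnegative, so
\[
H(m\,|\,Q_0)\le4\kappa I(m\,|\,Q_0)+C\kappa k.
\]
In other words, $Q_0$ satisfies \eqref{eq:defective} with $A=16\kappa$ and $B=C\kappa k$.

\medskip\noindent\emph{Step 4: Removing the defect.} By \eqref{eq:PQ} and \eqref{eq:ell},
\begin{equation}\label{eq:Q0P}
Q_0\otimes\gamma_0=e^{\ell-D+c}P,\qquad|c|\le C\kappa k.
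\end{equation}
By \eqref{eq:Herbst}, this density has $L^2(P)$ norm at most $e^{C\kappa k}$.

Let $S=\int\sqrt D\,\d P$. By \eqref{eq:Herbst},
\[
\int e^{-D}\,\d P\le e^{-S^2/4}+P(\sqrt D\le S/2)\le2e^{-S^2/8\kappa},
\]
so \eqref{eq:domination} gives $S\le C\kappa\sqrt k$. The $2$-Lipschitz function $\xi=\sqrt D+|\ell|/(7\sqrt k)$ therefore has $P$-mean at most $C\kappa\sqrt k$. Take $R=C_1\kappa\sqrt k$, with $C_1$ a large universal constant. Then $P(\xi>R)\le e^{-R^2/32\kappa}$, and the density in \eqref{eq:Q0P} is at least $e^{-CR^2}$ on $\{\xi\le R+1\}$.

Let $u=u(w)$ be locally Lipschitz with values in $[0,1]$. The Cauchy--Schwarz inequality and Lemma \ref{le:cutoff} give
\begin{align*}
\Var_{Q_0}(u)^2&\le\Big(\int\Big(u-\int u\,\d P\Big)^2e^{\ell-D+c}\,\d P\Big)^2\le e^{C\kappa k}\Var_P(u)\\
&\le e^{CR^2}\int|\nabla u|^2\,\d Q_0+e^{C\kappa k-R^2/32\kappa},
\end{align*}
with $C$ independent of $C_1$. Fix $C_1$ so that the last term is at most $\frac12e^{-4B-12}$. Then Lemma \ref{le:tighten} applies with $\epsilon=e^{-C\kappa^2k}$. Hence $Q_0$ satisfies $\LSI(\lambda_0)$ with $\lambda_0=e^{-C\kappa^2k}$.

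\medskip\noindent\emph{Step 5: Removing the smoothing.} We have $\mu_\Sigma=\int\eta^0_w\,Q_0(\d w)$. Let $\nu=h\mu_\Sigma$ with $h$ as in Step 2, and set $\bar h(w)=\int h\,\d\eta^0_w$ and $\nu_w=h\eta_w^0/\bar h(w)$. With $m=\bar hQ_0$,
\[
H(\nu\,|\,\mu_\Sigma)=H(m\,|\,Q_0)+\int H(\nu_w\,|\,\eta^0_w)\,\d m,\qquad I(\nu\,|\,\mu_\Sigma)=\int I(\nu_w\,|\,\eta^0_w)\,\d m.
\]
The vector $\nabla\log\bar h(w)$ is the difference of the barycenters of $\nu_w$ and $\eta^0_w$. Since $\eta_w^0$ satisfies $\LSI(1/2)$,
\[
|\nabla\log\bar h(w)|^2\le\mathcal W_2^2(\nu_w,\eta_w^0)\le4H(\nu_w\,|\,\eta^0_w)\le4I(\nu_w\,|\,\eta_w^0).
\]
Thus $I(m\,|\,Q_0)\le4I(\nu\,|\,\mu_\Sigma)$. We conclude that $H(\nu\,|\,\mu_\Sigma)\le(2/\lambda_0+1)I(\nu\,|\,\mu_\Sigma)$.
\end{proof}

\begin{rem}
The exponential dependence on $k$ is necessary. Let $\pi\propto e^{-v}$ on $\R$, where $v$ is a smooth, even double-well potential and a bounded perturbation of $x^2/2$. All tilts of $\pi^{\otimes(k+1)}$ satisfy a common log-Sobolev inequality, independent of $k$. Conditioning on $x_1=\dots=x_{k+1}$ produces the potential $(k+1)v$, whose two wells are separated by a barrier of height proportional to $k$. We do not claim that the exponent $2$ in \eqref{eq:constant} is optimal.
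\end{rem}

\subsection{Nonlinear constraints}\label{se:nonlinear}

Let $(M,\mu,F)$ be as in Section 2.1, and let $\Gamma=(\nabla F_a\cdot\nabla F_{a'})_{a,a'\le k}$. From now on $\Sigma$ denotes the regular part $\{F=0,\ \det\Gamma>0\}$ of the level set, with its induced Riemannian metric. Let $\sigma=e^{-V}(\det\Gamma)^{-1/2}\mathrm{vol}_\Sigma$ be the measure given by the coarea formula. When $Z:=\sigma(\Sigma)$ is positive and finite, the conditioned measure is $\mu_\Sigma=\sigma/Z$.

On $\{\det\Gamma>0\}$, define vector fields $X=(X_1,\dots,X_k)$ and their weighted divergences by
\[
X=\Gamma^{-1}\nabla F,\qquad b_a=\mathrm{div}X_a-\nabla V\cdot X_a.
\]
Up to sign, $b$ is the local Lagrange multiplier. For $A\ge1$, we call a point \emph{$A$-regular} if $\det\Gamma>0$ there and the operator norms of $\nabla F$, $X$, $\nabla X$ and $\nabla b$ at this point are at most $A$.

\begin{theorem}\label{th:nonlinear}
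Assume that $0<Z<\infty$ and that $\mu$ satisfies $\LSI(\lambda)$ on $F^\perp$.
\begin{enumerate}[(1)]
\item Let $U\subset\Sigma$ be open with $\mu_\Sigma(U)\ge1/2$, and suppose every point of $M$ within distance $1$ of $U$ is $A$-regular. Then, for each $\lambda'\in(0,\lambda)$, there is $B=B(\lambda,\lambda',A,k)$ such that
\[
\Ent_{\mu_\Sigma}(g^2)\le\frac2{\lambda'}\int|\nabla g|^2\,\d\mu_\Sigma+B\int g^2\,\d\mu_\Sigma
\]
for all Lipschitz $g$ with compact support in $U$.
\item Suppose every point of $M$ is $A$-regular and $\mu$ satisfies $\LSI(\lambda)$. Then $\mu_\Sigma$ satisfies a log-Sobolev inequality with a constant depending only on $(\lambda,A,k)$.
\end{enumerate}
\end{theorem}

Regularity near $\Sigma$ alone is not enough in (2). For the sine function on a circle, $\Sigma$ consists of two points.

We first introduce coordinates near $\Sigma$. Let $\Phi_s$ be the time-one flow of the vector field $s\cdot X$, so that $F\circ\Phi_s=F+s$. On the open set where they are defined, put
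\[
p(y)=\Phi_{-F(y)}(y)\in\Sigma,\qquad J(y)=F(y)\cdot\int_0^1b\big(\Phi_{-tF(y)}(y)\big)\,\d t.
\]

\begin{lemma}\label{le:tube}
The map $y\mapsto(x,s)=(p(y),F(y))$ is a diffeomorphism onto its image, and in these coordinates $\mu=e^J\sigma(\d x)\,\d s$. If $|s|\le R$ and the flow line from $y$ to $x$ consists of $A$-regular points, then at $y$
\[
|\d p|\le1+C|s|,\qquad|J-s\cdot b(x)|\le C,\qquad|\nabla J-b(x)\cdot\nabla F|\le C,
\]
where $C=C(A,R,k)$.
\end{lemma}
\begin{proof}
The inverse map is $(x,s)\mapsto\Phi_s(x)$. For fixed $s$, the map $\Phi_s$ translates $F$ by $s$, and by Liouville's formula its Jacobian at $x$ with respect to $\mu$ is $e^{J}$. The coarea formula then gives the expression for $\mu$.

Let $v(t)$ be the derivative of $y\mapsto\Phi_{-tF(y)}(y)$ in a unit direction $v$. Along the flow line it solves
\[
\nabla_tv(t)=-s\cdot\nabla_{v(t)}X-\d F_y(v)\cdot X,\qquad v(0)=v.
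\]
By Gronwall's lemma, $|v(t)|\le C$. Up to parallel transport, $X$ varies by at most $C|s|$ along the flow line. So $v(1)$ is within $C|s|$ of the parallel transport of $v-\d F_y(v)\cdot X(y)$. This last vector is the orthogonal projection of $v$ onto $\ker\d F_y$, which proves the first bound. The integral in the definition of $J$ is within $C$ of $b(x)$, and its gradient is at most $C$ because $|v(t)|\le C$. This proves the other two bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nonlinear}]
Constants $c,C>0$ depend only on $(\lambda,A,k)$, unless a subscript indicates otherwise.

(1) Lemma \ref{le:tube} applies on the tube $\mathcal T=\{\Phi_s(x):x\in U,\ |s|<1/A\}$. By Jensen's inequality, the average of $e^{s\cdot b(x)}$ over a centered ball is at least $1$. Hence
\begin{equation}\label{eq:tubemass}
\int_{\mathcal T}h\circ p\,\d\mu\ge cZ\int_Uh\,\d\mu_\Sigma\qquad\text{for all }h\ge0.
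\end{equation}
Taking $h=1$ gives $Z\le C$.

Let $\nu=g^2\mu_\Sigma$ be a probability measure. For $\delta<1/A$, let $\alpha$ be an even probability density on $\R^k$, supported in $\{|s|\le\delta\}$, with $\sqrt\alpha$ smooth. Draw independently $x\sim\nu$, $s\sim\alpha$ and a standard Gaussian $G\in\R^k$, and set $\theta=b(x)+G$. Let $r$ be the density of $\theta$, and let $\nu_\theta$ be the conditional law of $\Phi_s(x)$ given $\theta$. Then $\nu_\theta\in F^\perp$, because $s$ is centered and independent of $\theta$. Moreover,
\[
\frac{\d\nu_\theta}{\d\mu}=g^2(x)\,\frac{\gamma(\theta-b(x))}{r(\theta)}\,\frac{\alpha(s)}{Z}\,e^{-J}.
\]
The logarithm of the second factor has nonnegative mean, being a mutual information. We also have $\E J\le C$, since $\E[s\cdot b(x)]=0$. Therefore
\[
\E\,H(\nu_\theta\,|\,\mu)\ge H(\nu\,|\,\mu_\Sigma)-C_\delta.
\]
On the other hand, Lemma \ref{le:tube} gives
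\[
\Big|\nabla\log\frac{\d\nu_\theta}{\d\mu}+\nabla(\theta\cdot F)\Big|\le(1+C\delta)|\nabla\log g^2|(x)+C\big(1+|G|+|\nabla\log\alpha|(s)\big).
\]
Apply \eqref{eq:LSIperp} to $\nu_\theta$, with the multiplier $-\theta$, and take expectations:
\[
H(\nu\,|\,\mu_\Sigma)\le\frac1{2\lambda}\Big((1+C\delta)\sqrt{I(\nu\,|\,\mu_\Sigma)}+C_\delta\Big)^2+C_\delta.
\]
Choosing $\delta$ small and using Young's inequality proves (1).

(2) The vector fields are bounded and $M$ is complete, so $p$ is defined everywhere. Part (1) applies with $U=\Sigma$. Since $\Sigma$ is closed in $M$, cutting off extends its conclusion to all bounded locally Lipschitz $g$.

The functions $F$ and $b$ are Lipschitz and centered under $\mu$, the latter because it is the divergence of a bounded field. So $\xi=|F|+|b|$ satisfies $\int\xi^2\d\mu\le C$. On $\{\xi\le R+1\}$, Lemma \ref{le:tube} gives $|\d p|+|J|\le C_R$. Choosing $R$ with $\mu(\xi\le R)\ge1/2$ shows that $Z\ge c$. For $u:\Sigma\to[0,1]$ locally Lipschitz and any $R$, we deduce from \eqref{eq:tubemass} and Lemma \ref{le:cutoff} that
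\[
\Var_{\mu_\Sigma}(u)\le C\,\Var_\mu(u\circ p)\le C_R\int|\nabla u|^2\,\d\mu_\Sigma+\frac C{R^2}.
\]
For $R$ large, this verifies the second hypothesis of Lemma \ref{le:tighten}.
\end{proof}

\section{Applications of the conditioning principle}\label{se:applications}

\subsection{From Glauber to Kawasaki dynamics}

Let $L\ge2$, and let $\mu_L\propto e^{-V}$ be a probability measure on $\R^{\Lambda_L}$. For $m\in\R$, let $\mu_{L,m}$ be the measure conditioned on $\sum_x\varphi_x=mL^d$. The Kawasaki dynamics is the $\mu_{L,m}$-reversible diffusion whose Dirichlet form is the integral in \eqref{eq:Kawasaki} below.

\begin{corollary}\label{co:Kawasaki}
Suppose that $V$ is finite and $V+\frac K2|\cdot|^2$ is convex. Suppose that the measure proportional to $e^{\theta\sum_x\varphi_x}\mu_L$ is well defined and satisfies $\LSI(\lambda)$ for every $\theta\in\R$. Let $\lambda'$ be given by \eqref{eq:constant} with $k=1$. Then every $\mu_{L,m}$ satisfies $\LSI(\lambda')$, and for smooth $g$,
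\begin{equation}\label{eq:Kawasaki}
\Ent_{\mu_{L,m}}(g^2)\le\frac{L^2}{2\lambda'}\int\sum_{x\sim y}\Big(\frac{\partial g}{\partial\varphi_x}-\frac{\partial g}{\partial\varphi_y}\Big)^2\,\d\mu_{L,m}.
\end{equation}
\end{corollary}
\begin{proof}
The first claim is Theorem \ref{th:linear}. The gradient of $g$ along the hyperplane is a vector $v$ with $\sum_xv_x=0$. For such vectors, $\sum_{x\sim y}(v_x-v_y)^2\ge4\sin^2(\pi/2L)|v|^2\ge4L^{-2}|v|^2$.
\end{proof}

\subsection{Independent spins}

Let $\pi=e^{-v}$ be a probability density on $\R^j$ with all exponential moments finite. Assume that $v$ is finite and that $v+\frac K2|\cdot|^2$ is convex for some $K>0$. Let $\pi^\theta\propto e^{\theta\cdot x}\pi$, and let $\pi_{N,m}$ be $\pi^{\otimes N}$ conditioned on $\sum_ix_i=Nm$.

\begin{theorem}\label{th:product}
The measures $\pi_{N,m}$, for $N\ge2$ and $m\in\R^j$, satisfy a common log-Sobolev inequality if and only if the measures $\pi^\theta$, $\theta\in\R^j$, do.
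\end{theorem}
\begin{proof}
The tilts of $\pi^{\otimes N}$ in the constrained directions are the products $(\pi^\theta)^{\otimes N}$. Sufficiency follows from tensorization and Theorem \ref{th:linear} with $k=j$.

Conversely, fix $\theta$ and let $m$ be the mean of $\pi^\theta$. The density $\pi^\theta$ is bounded. Indeed, semiconvexity gives $\pi^\theta(x+h)\pi^\theta(x-h)\ge\pi^\theta(x)^2e^{-K|h|^2}$, and we may integrate the square root of this inequality in $h$. Let $p_N$ be the density of $\sum_i(x_i-m)$ under $(\pi^\theta)^{\otimes N}$. The first marginal of $\pi_{N,m}$ has density $\pi^\theta(x)p_{N-1}(m-x)/p_N(0)$, which converges to $\pi^\theta(x)$ by the local central limit theorem. The log-Sobolev inequality passes to this marginal and then to the limit.
\end{proof}

By the Holley--Stroock perturbation lemma, the condition holds whenever $v$ is a bounded perturbation of a strongly convex function. For $j=1$ this recovers the theorem of Menz and Otto \cite{MO13} for semiconvex potentials. Their result also allows bounded Lipschitz perturbations which are not semiconvex.

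\subsection{The $\varphi^4$ model up to the critical point}

Let $\mu_L$ be the measure defined by \eqref{eq:phi4}. By Griffiths' inequalities, the two-point functions are nonnegative and increase with the box to a translation-invariant limit $\langle\varphi_x\varphi_y\rangle$ on $\mathbb Z^d$. The \emph{susceptibility} is $\chi=\sum_y\langle\varphi_0\varphi_y\rangle$. It is finite for every $\beta$ below the critical point \cite{ABF87}.

We use two known results.
\begin{enumerate}[(a)]
\item For any $a_2\in\R$ and $h\in\R^{\Lambda_L}$, the covariance of $\varphi_x$ and $\varphi_y$ under the measure proportional to $e^{h\cdot\varphi}\mu_L$ lies between $0$ and $\int\varphi_x\varphi_y\,\d\mu_L$. The lower bound is the FKG inequality. The upper bound is the inequality of Ding, Song and Sun \cite{DSS23}, carried over to the $\varphi^4$ model in \cite{BD24}.
\item Suppose $\nabla^2V\ge-K$. Suppose that the measure proportional to $\exp(h\cdot x-t|x|^2/2-V(x))$ has covariance matrix at most $\chi\,\mathrm{Id}$, for all $h$ and all $t\in[0,K+1]$. Then the measure proportional to $e^{-V}$ satisfies $\LSI(e^{-(K+1)\chi})$ \cite{CE22,BBD24}. Indeed, along stochastic localization the expected entropy decays at rate at most $\chi$, and at time $K+1$ the potential is $1$-convex.
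\end{enumerate}

\begin{theorem}\label{th:phi4}
Let $d\ge1$, $a_4>0$, $a_2\in\R$ and $\beta\ge0$. The following are equivalent:
\begin{enumerate}[(1)]
\item $\chi<\infty$.
\item There is $\lambda'>0$ such that $\mu_{L,m}$ satisfies $\LSI(\lambda')$ for all $L\ge2$ and $m\in\R$.
\end{enumerate}
In this case the diffusive inequality \eqref{eq:Kawasaki} holds for all $L$ and $m$.
\end{theorem}
\begin{proof}
Assume (1). We have $\nabla^2V\ge-K$ with $K=|a_2|+2d\beta$. By Griffiths' second inequality, replacing $a_2$ by $a_2+t$ with $t\ge0$ decreases the two-point functions. By (a), the covariance matrices in (b) thus have nonnegative entries and row sums at most $\chi$. Their operator norms are therefore at most $\chi$. Since $h$ is arbitrary, (b) applies to every tilt of $\mu_L$. Corollary \ref{co:Kawasaki} now gives (2) and \eqref{eq:Kawasaki}.

Assume (2). Fix $h>0$ and an integer $l\ge1$, and let $L$ be a multiple of $2l$. Cut $\Lambda_L$ into two halves along a coordinate direction. Let the field $\mathbf h$ equal $h$ on one half and $-h$ on the other. By reflection symmetry, $\mathbf h\cdot\varphi$ is centered under each $\mu_{L,m}$. Applying \eqref{eq:Herbst} and averaging over $m$, we get
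\begin{equation}\label{eq:halves}
\log\int e^{\mathbf h\cdot\varphi}\,\d\mu_L\le\frac{h^2L^d}{2\lambda'}.
\end{equation}

Consider the model with any set of edges deleted and any external field bounded by $h$, and let $S=\max_x\E\varphi_x^2$. Integrating by parts at a site attaining the maximum gives
\[
a_4S^2\le1+KS+h\sqrt S.
\]
So second moments are bounded uniformly in $L$. By Jensen's inequality, deleting the $L^{d-1}$ edges between the two halves changes each log-partition function by $O(L^{d-1})$. The same is then true of the left-hand side of \eqref{eq:halves}.

After this deletion, flipping the spins in one half turns $\mathbf h$ into the constant field $h$. Expanding the exponential and using Griffiths' second inequality, we see that deleting further edges can only decrease the integral. Delete edges so as to cut $\Lambda_L$ into $(L/l)^d$ copies of $\Lambda_l$. Dividing by $L^d$ and sending $L\to\infty$ gives
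\[
l^{-d}\log\int e^{h\sum_x\varphi_x}\,\d\mu_l\le\frac{h^2}{2\lambda'}.
\]
Sending $h\to0$ gives $l^{-d}\sum_{x,y}\int\varphi_x\varphi_y\,\d\mu_l\le1/\lambda'$. By monotonicity in the box, the left-hand side tends to $\chi$ as $l\to\infty$. Hence $\chi\le1/\lambda'$.
\end{proof}

\section{Conditioned empirical measures and large deviations}\label{se:empirical}

Let $E$ be a compact connected Riemannian manifold without boundary. Let $\pi=e^{-v}\mathrm{vol}$ be a probability measure satisfying $\LSI(\lambda)$, with $v$ smooth. Let $f:E\to\R^k$ be smooth with $\int f\,\d\pi=0$, and set $\M=f^\perp$. We make two assumptions.
\begin{enumerate}[({A}1)]
\item The components of $f$ are eigenfunctions of $\Delta-\nabla v\cdot\nabla$.
\item For some $n_0$, the sum $f(x_1)+\dots+f(x_{n_0})$ has a bounded density under $\pi^{\otimes n_0}$.
\end{enumerate}
Assumption (A1) makes $\M$ invariant under the Fokker--Planck flow, as in \cite[Section 4.3]{CL25}. Assumption (A2) is the usual hypothesis of the local limit theorem.

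We use the notation of Section \ref{se:nonlinear}, with
\[
M=E^N,\qquad\mu=\pi^{\otimes N},\qquad F(x)=N^{-1/2}\sum_{i=1}^Nf(x_i),
\]
and we write $\Sigma_N$ and $\pi_N$ for $\Sigma$ and $\mu_\Sigma$. Thus $\pi_N$ is the law of $N$ independent samples of $\pi$, conditioned on $L_N:=\frac1N\sum_i\delta_{x_i}\in\M$.

\subsection{Dimension-free concentration}

\begin{theorem}\label{th:concentration}
For every $\lambda'\in(0,\lambda)$ and $r_0>0$, there is $C$ such that the following holds for all $N\ge C$. The measure $\pi_N$ is well defined, and if $u$ is $1$-Lipschitz for the induced Riemannian distance of $\Sigma_N$, with median $\mathrm{med}(u)$, then
\[
\pi_N\big(u\ge\mathrm{med}(u)+r\big)\le Ce^{-\lambda'r^2/2},\qquad0\le r\le r_0\sqrt N.
\]
\end{theorem}
\begin{proof}
All constants are independent of $N$, $u$ and $r$, and $N$ is taken large.

\medskip\noindent\emph{Step 1: Regularity.} The entries of $\Gamma$ are empirical averages of smooth functions, and such averages have gradients of size $O(N^{-1/2})$. The operator norms of $\nabla F$ and $\nabla^2F$ are $O(1)$ and $O(N^{-1/2})$. Moreover,
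\[
b=\Gamma^{-1}\mathcal LF+\nabla(\Gamma^{-1})\cdot\nabla F.
\]
These two terms are $N^{1/2}$ and $N^{-1/2}$ times fixed functions of finitely many empirical averages, and those functions are smooth where $\Gamma$ is invertible. Let $\omega$ be the smallest eigenvalue of $\Gamma$. It follows that, for each $\eta>0$, all points with $\omega\ge\eta/2$ are $A_\eta$-regular. Note also that $\omega$ is $CN^{-1/2}$-Lipschitz.

For $\theta\ne0$, the critical set of $\theta\cdot f$ is $\pi$-null. Otherwise $\sum_{i\le n_0}\theta\cdot f(x_i)$ would be a critical value with positive probability, contradicting (A2) and Sard's theorem. In particular, $\bar\Gamma:=\int\Gamma\,\d\mu$ is positive definite. Set
\[
\xi=|F|+|\mathcal LF|+\sqrt N\,|\Gamma-\bar\Gamma|.
\]
Each term is the norm of a normalized sum of centered i.i.d.\ variables. So $\xi$ is $C$-Lipschitz and $\int\xi^2\d\mu\le C$. For fixed $R$ and large $N$, the flow lines defining $p$ on $\{\xi\le R+1\}$ stay in $\{\Gamma\ge\bar\Gamma/2\}$. Lemma \ref{le:tube} then gives
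\begin{equation}\label{eq:typical}
|\d p|+|J|\le C_R\quad\text{on }\{\xi\le R+1\}.
\end{equation}
Choosing $R$ with $\mu(\xi\le R)\ge1/2$, we deduce that $Z\ge c>0$.

\medskip\noindent\emph{Step 2: The degenerate set is negligible.} Let $O\subset E^N$ be open and contained in $E^{n_0}\times O'$. By Lemma \ref{le:tube} and Fatou's lemma, $\sigma(O)$ is at most the lower limit, as $\delta\to0$, of $\mu(O\cap\{|F|<\delta\})$ divided by the volume of the $\delta$-ball. Integrating first in $x_1,\dots,x_{n_0}$ and using (A2), we obtain
\begin{equation}\label{eq:sigmaO}
\sigma(O)\le CN^{k/2}\,\pi^{\otimes(N-n_0)}(O').
\end{equation}
In particular $Z<\infty$, so $\pi_N$ is well defined.

Fix a finite $\eta$-net of the unit sphere of $\R^k$. If $\omega<3\eta$, then $\sum_{i>n_0}|\nabla(\theta\cdot f)(x_i)|^2\le C\eta N$ for some $\theta$ in the net, with $C$ independent of $\eta$. For each $\theta$, this event has probability at most
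\[
e^{CN}\Big(\int e^{-|\nabla(\theta\cdot f)|^2/\eta}\,\d\pi\Big)^{N-n_0}.
\]
By Dini's theorem, the integral tends to $0$ as $\eta\to0$, uniformly in $|\theta|=1$. Using \eqref{eq:sigmaO} and $Z\ge c$, we may thus fix $\eta$ so that
\begin{equation}\label{eq:degenerate}
\pi_N(\omega<3\eta)\le e^{-TN},\qquad T:=\lambda r_0^2+1.
\end{equation}
Let $U=\Sigma_N\cap\{\omega>\eta\}$ and $\zeta=\min\big((\omega/\eta-2)_+,1\big)$. On $\Sigma_N$, the function $\zeta$ is $1$-Lipschitz and compactly supported in $U$.

\medskip\noindent\emph{Step 3: Tightness.} Replace $u$ by $\min\big((u-\mathrm{med}(u))_+,r\big)$. For $r_1>0$, let $u_1=\min(u/r_1,1)$, and extend $u_1\circ p$ by zero where $p$ is undefined. Combining \eqref{eq:tubemass}, \eqref{eq:typical}, \eqref{eq:degenerate} and Lemma \ref{le:cutoff},
\begin{equation}\label{eq:tight}
\pi_N(u>r_1)\le2\Var_{\pi_N}(u_1)\le C\,\Var_\mu(u_1\circ p)+2e^{-TN}\le\frac{C_R}{r_1^2}+\frac C{R^2}+2e^{-TN}.
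\end{equation}
This can be made arbitrarily small by taking $R$, then $r_1$, and then $N$ large.

\medskip\noindent\emph{Step 4: Herbst's argument.} By tensorization, (A1) and Lemma \ref{le:submanifold}(2), $\mu$ satisfies $\LSI(\lambda)$ on $F^\perp$. Fix $\lambda_1\in(\lambda',\lambda)$, and let
\[
m(t)=\int\zeta^2e^{tu}\,\d\pi_N\ge\tfrac12,\qquad1\le t\le2+\lambda r_0\sqrt N.
\]
Apply The\-o\-rem \ref{th:nonlinear}(1), with constant $\lambda_1$, to $g=\zeta e^{tu/2}$. The terms involving $\nabla\zeta$ or $\log\zeta$ vanish a.e.\ outside $\{\omega<3\eta\}$. By \eqref{eq:degenerate}, they are at most $Cte^{tr-TN}\le m(t)$. Hence
\[
tm'(t)-m(t)\log m(t)\le\Big(\frac{t^2}{2\lambda_1}+B+1\Big)m(t).
\]
Divide by $t^2m(t)$ and integrate to get
\begin{equation}\label{eq:laplace}
\log m(t)\le\frac{t^2}{2\lambda_1}+t\big(\log m(1)+B+1\big).
\end{equation}
In particular $m(2)\le C_2m(1)^2$. By the Cauchy--Schwarz inequality,
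\[
m(1)\le e^{r_1}+m(1)\sqrt{C_2\,\pi_N(u>r_1)}.
\]
By \eqref{eq:tight}, we can choose $r_1$ so that the square root is at most $1/2$. Thus $m(1)\le C$. For $r\ge1/\lambda_1$, take $t=\lambda_1r$ in \eqref{eq:laplace} to find
\[
\pi_N(u\ge r)\le e^{-tr}m(t)+e^{-TN}\le e^{-\lambda_1r^2/2+Cr}+e^{-TN}\le Ce^{-\lambda'r^2/2}.
\]
For smaller $r$, the claim holds after increasing $C$.
\end{proof}

\subsection{Large deviations in the induced distance}

Recall that $\D_\M(\nu,\nu')$ is the infimum of the $\mathcal W_2$-lengths of curves in $\M$ joining $\nu$ to $\nu'$.

\begin{corollary}\label{co:LD}
For every $r>0$,
\[
\limsup_{N\to\infty}\frac1N\log\pi_N\big(\D_\M(L_N,\pi)\ge r\big)\le-\frac{\lambda r^2}{2}.
\]
\end{corollary}
\begin{proof}
We first bound $\D_\M(\nu,\pi)$ by the length of the Fokker--Planck flow $(\nu_t)$ started from $\nu\in\M$, as in \cite[Section 3.3]{CL25}. This flow stays in $\M$ by (A1), and its speed is at most $I(\nu_t\,|\,\pi)^{1/2}$. Since $E$ is compact, the Li--Yau inequality gives $I(\nu_t\,|\,\pi)\le C/t$ for $t\le1$. The entropy dissipation identity and $\LSI(\lambda)$ bound the length after time $\tau$, as in \cite{OV00}. Thus
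\[
\D_\M(\nu,\pi)\le C\sqrt\tau+\sqrt{2H(\nu_\tau\,|\,\pi)/\lambda},\qquad0<\tau\le1.
\]
The heat kernel is smooth, so $H(\nu_\tau\,|\,\pi)$ is a bounded, weakly continuous function of $\nu$ which vanishes at $\pi$. Hence $\D_\M(\nu,\pi)$ is finite, and it tends to $0$ as $\nu\to\pi$ weakly in $\M$. By \eqref{eq:sigmaO} and Hoeffding's inequality, $L_N\to\pi$ weakly in $\pi_N$-probability. So the median of $\D_\M(L_N,\pi)$ tends to $0$.

A curve in $\Sigma_N$ of length $l$ induces a curve of empirical measures in $\M$ of length at most $l/\sqrt N$. Therefore $u=\sqrt N\,\D_\M(L_N,\pi)$ is $1$-Lipschitz on $\Sigma_N$. Apply Theorem \ref{th:concentration} with $r_0=r$, and let $\lambda'\uparrow\lambda$.
\end{proof}

\begin{thebibliography}{GOVW09}
\small
\bibitem[ABF87]{ABF87} M. Aizenman, D. J. Barsky and R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47 (1987).
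\bibitem[Aid98]{Aid98} S. Aida. Uniform positivity improving property, Sobolev inequalities, and spectral gaps. \emph{J. Funct. Anal.} 158 (1998).
\bibitem[AS94]{AS94} S. Aida and I. Shigekawa. Logarithmic Sobolev inequalities and spectral gaps: perturbation theory. \emph{J. Funct. Anal.} 126 (1994).
\bibitem[BB19]{BB19} R. Bauerschmidt and T. Bodineau. A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.} 276 (2019).
\bibitem[BBD24]{BBD24} R. Bauerschmidt, T. Bodineau and B. Dagallier. Stochastic dynamics and the Polchinski equation: an introduction. \emph{Probab. Surv.} 21 (2024).
\bibitem[BBD25]{BBD25} R. Bauerschmidt, T. Bodineau and B. Dagallier. Kawasaki dynamics beyond the uniqueness threshold. \emph{Probab. Theory Related Fields} (2025).
\bibitem[BD24]{BD24} R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77 (2024).
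\bibitem[BGL14]{BGL14} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem[BM13]{BM13} F. Barthe and E. Milman. Transference principles for log-Sobolev and spectral-gap with applications to conservative spin systems. \emph{Comm. Math. Phys.} 323 (2013).
\bibitem[Cap03]{Cap03} P. Caputo. Uniform Poincar\'e inequalities for unbounded conservative spin systems: the non-interacting case. \emph{Stochastic Process. Appl.} 106 (2003).
\bibitem[CE22]{CE22} Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{Proc. FOCS} (2022).
\bibitem[CG03]{CG03} E. A. Carlen and W. Gangbo. Constrained steepest descent in the 2-Wasserstein metric. \emph{Ann. of Math.} 157 (2003).
\bibitem[Cha03]{Cha03} D. Chafa\"i. Glauber versus Kawasaki for spectral gap and logarithmic Sobolev inequalities of some unbounded conservative spin systems. \emph{Markov Process. Related Fields} 9 (2003).
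\bibitem[Cha04]{Cha04} D. Chafa\"i. Entropies, convexity, and functional inequalities. \emph{J. Math. Kyoto Univ.} 44 (2004).
\bibitem[CL25]{CL25} L.-P. Chaintron and D. Lacker. Geodesic convexity and strengthened functional inequalities in submanifolds of Wasserstein space. arXiv:2508.13698.
\bibitem[CLP23]{CLP23} G. Conforti, D. Lacker and S. Pal. Projected Langevin dynamics and a gradient flow for entropic optimal transport. arXiv:2309.08598.
\bibitem[CMR02]{CMR02} N. Cancrini, F. Martinelli and C. Roberto. The logarithmic Sobolev constant of Kawasaki dynamics under a mixing condition revisited. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38 (2002).
\bibitem[CP26]{CP26} L.-P. Chaintron and M. Picco. A Dacorogna--Moser construction of transport maps on $\R^d$ with application to geodesics on the space of couplings. arXiv:2607.23241.
\bibitem[DSS23]{DSS23} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186 (2023).
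\bibitem[Fra97]{Fra97} M. Fradelizi. Sections of convex bodies through their centroid. \emph{Arch. Math.} 69 (1997).
\bibitem[GOVW09]{GOVW09} N. Grunewald, F. Otto, C. Villani and M. G. Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45 (2009).
\bibitem[KM20]{KM20} Y. Kwon and G. Menz. Uniform LSI for the canonical ensemble on the 1D-lattice with strong, finite-range interaction. \emph{ESAIM Probab. Stat.} 24 (2020).
\bibitem[LPY02]{LPY02} C. Landim, G. Panizo and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for unbounded conservative spin systems. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38 (2002).
\bibitem[LY93]{LY93} S. L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.} 156 (1993).
\bibitem[Men11]{Men11} G. Menz. LSI for Kawasaki dynamics with weak interaction. \emph{Comm. Math. Phys.} 307 (2011).
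\bibitem[MO13]{MO13} G. Menz and F. Otto. Uniform logarithmic Sobolev inequalities for conservative spin systems with super-quadratic single-site potential. \emph{Ann. Probab.} 41 (2013).
\bibitem[OV00]{OV00} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173 (2000).
\bibitem[RW01]{RW01} M. R\"ockner and F.-Y. Wang. Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups. \emph{J. Funct. Anal.} 185 (2001).
\bibitem[Var93]{Var93} S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. \emph{Asymptotic Problems in Probability Theory}, Pitman Res. Notes Math. Ser. 283, 1993.
\bibitem[Wan24]{Wan24} S. Wang. Uniform log-Sobolev inequalities for mean field particles with flat-convex energy. Preprint, 2024.
\bibitem[Yau96]{Yau96} H.-T. Yau. Logarithmic Sobolev inequality for lattice gases with mixing conditions. \emph{Comm. Math. Phys.} 181 (1996).
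\end{thebibliography}

\end{document}
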